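\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}

\title{On Sums of Two Squares and Values of Binary Quadratic Forms Expressible as Sumsets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction.}

We first fix some notation. For a set $A$ of real numbers, $A(x)$ is the number of its elements in $(0,x]$, and $tA=\{ta : a\in A\}$. We write $A\approx B$ if $A$ and $B$ differ in only finitely many elements. We put
$$
\square=\{0,1,4,9,\dots\},\qquad S=\square+\square .
$$
The $\ell$-adic valuation is $v_\ell$, and $p\,\|\,n$ means that $v_p(n)=1$. The symbols $\ll$, $\gg$, $\asymp$ and $\sim$ have their usual meanings. A {\it form} is a primitive, positive definite, integral binary quadratic form $f$. Its discriminant is $D<0$, and its set of values is $V_f=f(\Z^2)$. An odd prime $p$ is {\it inert} if $(D/p)=-1$. For such a prime, no $n\in V_f$ has $p\,\|\,n$.

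Ostmann \cite{Ostmann} began the study of sets which agree, up to finitely many elements, with a sumset $A+B$ having $|A|,|B|\geq 2$, and he conjectured that the primes are not such a set. Elsholtz \cite{Elsholtz} showed that both summands would need counting functions $x^{1/2+o(1)}$, and so ruled out three summands. Croot and Elsholtz \cite{CE} treated three summands for thin sets of primes, under a regularity hypothesis. Elsholtz and Harper \cite{EH} obtained the bound $x^{1/2+o(1)}$ for many multiplicatively defined sets. A proof of Ostmann's conjecture has recently been announced by OpenAI \cite{OpenAI}; we do not use it.

The expectation behind this work is that the summands of a sifted set must consist of values of quadratic polynomials, so that the set itself comes from a binary quadratic form. Green and Harper \cite{GH} made this precise in their inverse large sieve conjectures, and recent progress is in \cite{CMPY}. The natural test is a sifted set which really is a sumset. Elsholtz and Stadlmann \cite{ES} raised the following problem:
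\begin{quote}
In which ways can the set $S$ of sums of two squares be written as a sumset?
\end{quote}
They proved that if $A+B=S$ and $|A|,|B|\geq2$, then
$$
{\sqrt{x}\over(\log x)^{9/2}}\ \ll\ A(x),\ B(x)\ \ll\ \sqrt{x}(\log x)^4 ,
$$
and they gave many examples in which $A$ and $B$ are proper subsets of $\square$.

We answer this question, and we allow finitely many exceptions as Ostmann did. The squares are then not the only solution. Let
$$
A_*=\{x^2/5\ :\ x\equiv\pm1\ ({\rm mod}\ 5)\},\qquad
B_*=\{y^2/5\ :\ y\equiv\pm2\ ({\rm mod}\ 5)\}.
$$
Each $n\in A_*+B_*$ is a positive integer with $5n\in S$, so $n\in S$. Conversely, each positive $n\in S$ is the norm of a Gaussian integer $\xi$ coprime to $1-2i$. After multiplying by a unit we have $\xi\equiv1\pmod{1-2i}$. Then $(1+2i)\xi$ has norm $5n$ and is $\equiv1+2i\pmod 5$. Thus $A_*+B_*=S\setminus\{0\}$. Shifting the summands by $\mp1/5$, this reads
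$$
\{0,3,7,16,24,\dots\}+\{1,2,10,13,29,\dots\}\ =\ S\setminus\{0\}.
$$
Our main result is that there is no third example.

\begin{theorem}{\bf (Main Theorem)}\label{main}
Let $A$ and $B$ be sets of integers with $|A|,|B|\geq2$ and $A+B\approx S$. Then, after possibly interchanging $A$ and $B$, there is a rational number $t$ such that either
$$
A-t\subseteq\square\quad{\rm and}\quad B+t\subseteq\square,
$$
or
$$
A-t\subseteq A_*\quad{\rm and}\quad B+t\subseteq B_* .
$$
In both cases $A(x)\asymp B(x)\asymp\sqrt{x}$.
\end{theorem}

\begin{corollary}\label{cor}
Let $A,B\subseteq\Z$. If $A+B=S$ and $|A|,|B|\geq2$, then $A-t$ and $B+t$ consist of squares for some integer $t$. If $A+A\approx S$, then $A$ consists of squares and $A(x)\sim\sqrt{x}$.
\end{corollary}

\noindent{\bf Note:} We do not determine exactly which subsets of the two examples still work. That question involves Landau's problem: if there are infinitely many primes $n^2+1$, then $A=B=\square\setminus\{1\}$ already fails.
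\bigskip

Every diagonal form gives a sumset, so one can ask the same question about any form. It is convenient to allow rational translates.
\bigskip

\noindent{\bf Definition.} A {\it decomposition} of $V_f$ is a pair $(A,B)$ of sets of rational numbers with $|A|,|B|\geq2$, $A+B\subseteq\Z$ and $A+B\approx V_f$. A prime $\ell$ is {\it one-sided} for $f$ if the Hilbert symbol $(-1,D)_\ell$ equals $-1$.
\bigskip

In a decomposition, each summand is bounded below and lies in one coset of $\Z$. Hence only finitely many pairs $(a,b)$ have $a+b\notin V_f$. An odd prime $\ell$ is one-sided exactly when $\ell\equiv3\pmod4$ and $v_\ell(D)$ is odd. Since $D<0$, Hilbert reciprocity shows that the number of one-sided primes is odd. For $x^2+y^2$ the only one is $2$.

\begin{conjecture}\label{conj}
For every decomposition $(A,B)$ of $V_f$ there are rational numbers $t$ and $u,v>0$, with $-Duv$ a rational square, such that
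$$
A-t\subseteq u\,\square,\qquad B+t\subseteq v\,\square,\qquad A(x)\asymp B(x)\asymp\sqrt{x}.
$$
\end{conjecture}

\begin{theorem}\label{general}
Conjecture \ref{conj} holds for every form with more than one one-sided prime.
\end{theorem}

This covers all forms of almost all discriminants. It leaves open the forms, other than $x^2+y^2$, with exactly one one-sided prime. We deduce that the analogue of Ostmann's conjecture holds for almost all forms of almost all fundamental discriminants.

\begin{theorem}\label{almost_all}
Let $D<0$ be a fundamental discriminant with at least two prime factors $\equiv3\pmod4$. Then $V_f$ has a decomposition for only $O(2^{\omega(D)})$ of the classes of forms $f$ of discriminant $D$. Here $\omega(D)$ is the number of prime factors of $D$, and the implied constant is absolute.
\end{theorem}

By Siegel's theorem there are $|D|^{1/2+o(1)}$ classes in all. When $4\mid D$, the diagonal forms show that the bound is sharp up to the constant.

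The proofs do not go through a general inverse theorem for the large sieve. They use the self-similarity of $V_f$. The symbol $(n,D)_\ell$ takes the same value for all nonzero $n\in V_f$. Let $C_\ell$ consist of $0$ and all $w\in\Q_\ell^*$ for which $(w,D)_\ell$ has this value. Then $C_\ell$ is closed and contains $V_f$. If $\ell$ is one-sided, then $C_\ell\cap(-C_\ell)=\{0\}$, so $C_\ell$ behaves like a half-line. This forces $A$ and $-B$ to touch at exactly one $\ell$-adic point, which we call the centre.

Magnifying about the centre gives decompositions in which even small numbers must be represented. From this we find, in each summand, a dense part of a dilate of a multiplicative semigroup of rank three. For $x^2+y^2$ this step is elementary, and it comes down to the fact that $21$ and $33$ are not in $S$. For Theorem \ref{general} it uses Furstenberg's $\times2,\times3$ theorem.

Such a semigroup is very thin, but by the method of Gupta and Murty \cite{GM} and Heath-Brown \cite{HB} it fills half of the residue classes for many primes. As in \cite{Elsholtz}, each summand can then be used to sieve the other. This makes both summands quadratic at one large scale. A stability argument, in the spirit of those in \cite{GH}, carries the structure to all larger scales.

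\section{Proof of the Main Theorem (Theorem \ref{main}).}

We need one lemma and three propositions, whose proofs are given in later sections.

\begin{lemma}\label{translates}
Let $(A,B)$ be a decomposition of $V_f$ and let $m\geq1$ be an integer. Any finite union of sets $a+B$ and $A+b$, with $a\in A$ and $b\in B$, misses infinitely many elements of $m^2V_f$.
\end{lemma}

\begin{proposition}\label{centre}
Let $(A,B)$ be a decomposition of $V_f$ and let $\ell$ be one-sided. The closures of $A$ and $-B$ in $\Q_\ell$ have exactly one common point $z$, the {\it centre}. Every neighbourhood of $z$ contains infinitely many elements of $A$ and of $-B$. For all $a\in A$ and $b\in B$ we have $a-z\in C_\ell$, $b+z\in C_\ell$, and
\begin{equation}\label{no_cancel}
\min\bigl(v_\ell(a-z),\,v_\ell(b+z)\bigr)\ \geq\ v_\ell(a+b)-v_\ell(4).
\end{equation}
\end{proposition}

\begin{proposition}\label{two_adic}
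Let $(A,B)$ be a decomposition of $S$ with $2$-adic centre $z$. Then $z$ is rational, and there is a constant $c\in\{1,2,1/5,2/5\}$ with the following properties.
\begin{enumerate}
\item[(a)] Each of $A-z$ and $B+z$ contains $c\,4^i$ for all large $i$ in some residue class modulo $2$.
\item[(b)] All large finite values of $v_2(a-z)$, for $a\in A$, have the parity of $v_2(c)$.
\end{enumerate}
\end{proposition}

Given distinct primes $\ell_1,\ell_2,\ell_3$ and $e\in\Z_{\geq0}^3$, we write
$$
g(e)=\ell_1^{2e_1}\ell_2^{2e_2}\ell_3^{2e_3}.
$$

\begin{proposition}\label{sieve_prop}
Given a form $f$, distinct primes $\ell_1,\ell_2,\ell_3$ and $K\geq1$, there is a positive integer $M$ for which the following holds. Let $U_1,U_2\subseteq\Z\cap[-K,\infty)$, let $k\leq K$ be a positive integer, and suppose that:
\begin{enumerate}
\item[(i)] no $n\in U_1+U_2$ has $p\,\|\,n$ for an inert prime $p>K$;
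\item[(ii)] $kq\in U_1+U_2$ for every prime $q\in V_f$ with $q>K$;
\item[(iii)] for $j=1,2$ there is an integer $\alpha_j$, with $0<|\alpha_j|\leq K$, such that the vectors $e$ with $\alpha_jg(e)\in U_j$ occupy at least $M^3/K$ classes of $(\Z/M\Z)^3$.
\end{enumerate}
Then there are positive squarefree integers $d_1,d_2$ with $-Dd_1d_2\in\square$ such that $U_j\subseteq d_j\square$ and $U_j(x)\gg\sqrt{x}$ for $j=1,2$.
\end{proposition}

Proposition \ref{two_adic} supplies one generator of the semigroup needed in (iii). The next lemma supplies two more.

\begin{lemma}\label{zoom}
Let $(A,B)$ be a decomposition of $S$ with centre $0$ and constant $c$, and let $p\in\{3,7\}$. There is a decomposition $(A',B')$ of $S$, also with centre $0$ and constant $c$, such that $p^2A'\subseteq A$ and $p^2B'\subseteq B$.
\end{lemma}

\noindent{\bf Proof.} By Proposition \ref{two_adic}(a), $A$ and $B$ lie in $\frac15\Z$, so they can be reduced modulo $p^2$. The order of $16$ is $3$ modulo $9$ and $21$ modulo $49$. Its powers therefore give all squares of units modulo $p^2$.

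Suppose that $a/c$ is a non-residue modulo $p$ for some $a\in A$. Then $(p-a)/c$ is the square of a unit modulo $p^2$. So there are arbitrarily large $b=c4^i\in B$ with $a+b\equiv p\pmod{p^2}$, which is impossible. The same applies with $A$ and $B$ interchanged. Since $-1$ is a non-residue, $p\mid a+b$ now forces $p\mid a$ and $p\mid b$. Put
$$
A'=\{a/p^2 : a\in A,\ p\mid a\},\qquad B'=\{b/p^2 : b\in B,\ p\mid b\}.
$$
The multiples of $p$ in $S$ form the set $p^2S$, so $A'+B'\approx S$. By Lemma \ref{translates}, both $A'$ and $B'$ are infinite. All but finitely many pairs in $A'\times B'$ have an integer sum, and hence all do. Thus $(A',B')$ is a decomposition of $S$.

Let $z'$ be its centre and $c'$ its constant. The point $p^2z'$ is in the closures of both $A$ and $-B$, so $z'=0$. Hence $A$ contains $p^2c'4^i$ for arbitrarily large $i$. As $A$ lies in one coset of $\Z$, the numbers $c$ and $c'$ have the same denominator. By Proposition \ref{two_adic}(b), they have the same numerator. \qed
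\bigskip

Now let $A$ and $B$ be as in the Main Theorem. Let $t$ be the centre, which is rational, and replace $(A,B)$ by $(A-t,B+t)$. By Proposition \ref{two_adic} and repeated use of Lemma \ref{zoom}, for any $r,s\geq0$ each of $A$ and $B$ contains
$$
c\,4^i\,9^r\,49^s
$$
for all large $i$ in some residue class modulo $2$.

Let $k\in\{1,5\}$ be the denominator of $c$, and put $U_1=kA$ and $U_2=kB$. Take $(\ell_1,\ell_2,\ell_3)=(2,3,7)$ and $\alpha_1=\alpha_2=kc$. For every $M$, the vectors in (iii) occupy at least half of $(\Z/M\Z)^3$. The other hypotheses of Proposition \ref{sieve_prop} hold once $K$ is large.

Since $D=-4$, we obtain a single squarefree $d$ with $U_1,U_2\subseteq d\,\square$, and $U_j(x)\asymp\sqrt x$. By (ii) we have $d\mid k$. If $k=1$, then $A,B\subseteq\square$.

If $k=5$, then all elements of $U_1$ lie in one class modulo $5$. This class is nonzero, since it contains a power of $2$. So again $d=1$, and the class is $1$ or $-1$. The set $U_2$ lies in the opposite class. Hence one of $A,B$ is contained in $A_*$ and the other in $B_*$. This proves the Main Theorem.
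\bigskip

\noindent{\bf Proof of Corollary \ref{cor}.} The first claim holds because $0\notin A_*+B_*$.

If $A=B$ and $z$ is the centre, then so is $-z$, and hence $t=z=0$. As $A_*$ and $B_*$ are disjoint, $A\subseteq\square$. By a theorem of Fouvry and Iwaniec \cite[Theorem 1]{FI}, for any set $Y$ of positive integers with positive upper density there are infinitely many primes $w^2+y^2$ with $y\in Y$. A prime is a sum of two squares in at most one way. So $\{y\geq1 : y^2\notin A\}$ has density zero. \qed

\section{Proof of Theorem \ref{general}.}

The number of one-sided primes is odd, so we can choose three of them, $\ell_1,\ell_2,\ell_3$. They divide $2D$, so none is inert. Translate so that $A,B\subseteq\Z$, and let $z_i\in\Z_{\ell_i}$ be the three centres. We will use the following lemma, which is proved in Section \ref{technical}.

\begin{lemma}\label{rigid}
Let $d\geq1$ and $u$ be integers, and let $W$ be a set of positive integers of positive upper density. Suppose that for every large inert $p$, no $w\in W$ has $p\,\|\,u+dw^2$. Then $-Ddu\in\square$.
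\end{lemma}

Our first task is to find a rational number which can stand in for all three centres. For $e\in\Z_{\geq0}^3$ let $z(e)$ be an integer with $z(e)\equiv z_i\pmod{\ell_i^{2e_i}}$ for each $i$. The point
$$
\theta(e)=z(e)/g(e)\ \in\ \R/\Z
$$
does not depend on this choice, and $g(e')\theta(e+e')=\theta(e)$.

Let $\Omega$ be the set of limit points of $\theta(e)$ as $\min e_i\to\infty$. It is closed and non-empty, and multiplication by any $\ell_i^2$ maps it into itself. By Furstenberg's theorem (Lemma \ref{furstenberg}), $\Omega$ contains a rational number $\rho$. After multiplying by some $g(e)$, we may assume that the denominator $k$ of $\rho$ is coprime to $\ell_1\ell_2\ell_3$.

Fix distinct $a_1,a_2\in A$, distinct $b_1,b_2\in B$, and an inert prime $p_0$ not dividing $(a_1-a_2)(b_1-b_2)$. By Lemma \ref{forms}, there is a finite set $\cN\subset V_f\setminus\{0\}$ meeting every reduced class modulo $p_0^2$. Put
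$$
K=8k\max\cN+4k,
$$
and let $M$ be given by Proposition \ref{sieve_prop}.

Choose $e$ with $\min e_i$ very large and with $\theta(e)$ at distance less than $1/g(M,M,M)$ from $\rho$. Put
$$
g=g(e)/g(M,M,M),\qquad t=z(e)-\rho\,g(e).
$$
For a suitable choice of the integer $z(e)$ we have
\begin{equation}\label{t_props}
kt\in\Z,\qquad |t|<g,\qquad v_{\ell_i}(t-z_i)\geq2e_i\quad(i=1,2,3).
\end{equation}
We may assume that $A,B\subseteq[-g,\infty)$, and that $g$ exceeds the absolute values of $a_1,a_2,b_1,b_2$ and of all elements of the symmetric difference of $A+B$ and $V_f$. Define
$$
U_1=\Z\cap{k\over g}(A-t),\qquad U_2=\Z\cap{k\over g}(B+t).
$$
Both sets lie in $[-2k,\infty)$. We check the hypotheses of Proposition \ref{sieve_prop}.

An element of $U_1+U_2$ equals $k(a+b)/g$ with $g\mid a+b$. By the choice of $g$ we have $a+b\in V_f$, and so (i) holds.

Next let $n\in V_f\setminus\{0\}$, and let $h=g(e')$ with $0\leq e_i'<M$. The number $4ghn$ is in $V_f$ and exceeds $g$, so it equals some $a+b$. By (\ref{no_cancel}) and (\ref{t_props}), the integers $k(a-t)$ and $k(b+t)$ are divisible by $gh$. Thus there are integers $\alpha,\beta\geq-2k$ with
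\begin{equation}\label{alpha_beta}
\alpha+\beta=4kn,\qquad \alpha h\in U_1,\qquad \beta h\in U_2 .
\end{equation}
The case $h=1$ gives (ii), with $4k$ in place of $k$.

Fix $h$, and suppose that $\alpha=0$ in (\ref{alpha_beta}) for every $n\in\cN$. Then $t\in A$ and $4gh\,\cN-t\subseteq B$. For $j=1$ or $2$ we have $a_j\not\equiv t\pmod{p_0}$, and then $p_0\,\|\,a_j-t+4ghn$ for some $n\in\cN$. This element of $A+B$ exceeds $g$, which is a contradiction.

So for each of the $M^3$ values of $h$ there is an $\alpha$ with $0<|\alpha|\leq K/2$ and $\alpha h\in U_1$. Some $\alpha$ serves at least $M^3/K$ values of $h$. The same argument applies to $U_2$, and (iii) follows.

Proposition \ref{sieve_prop} now gives $d_1,d_2$, and a set $W$ of positive lower density such that $gd_2w^2\in k(B+t)$ for all $w\in W$. For any $a\in A$, apply Lemma \ref{rigid} with $u=k(a-t)$ and $d=gd_2$. Since $g$ and $-Dd_1d_2$ are squares, we get $k(a-t)\in d_1\square$. In the same way $k(B+t)\subseteq d_2\square$. The lower bounds for $A(x)$ and $B(x)$ follow from those for $U_j(x)$, and the theorem is proved.

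\section{Proof of Theorem \ref{almost_all}.}

Suppose that $V_f$ has a decomposition $(A,B)$. By Theorem \ref{general} we may assume that $A\subseteq u\,\square$ and $B\subseteq v\,\square$, where $-Duv$ is a rational square. All elements of $A$ and $B$ have the same denominator $k$, and $kA$ lies in one reduced class modulo $k$. We first show that $k$ is bounded.

Fix a large prime $q\in V_f$, and let $m$ be any large inert prime. Write $qm^2=a+b$ with $a=ux^2\in A$ and $b=vy^2\in B$. Since $-uv$ is a non-residue modulo $m$, both $x$ and $y$ are divisible by $m$. Hence $ka=m^2r$ and $kb=m^2s$, where $r\in ku\,\square$ and $s\in kv\,\square$ are integers with $r+s=kq$. The number
$$
\gamma=r-s+2\sqrt{-rs}
$$
is an algebraic integer of $\Q(\sqrt D)$ with norm $k^2q^2$. There are at most $6\tau(k^2q^2)=18\tau(k^2)$ such integers, where $\tau$ is the divisor function.

Now $\gamma$ determines $r$, and so it determines $m^2$ modulo $k$. The large inert primes occupy at least $\varphi(k)/2$ reduced classes modulo $k$, and squaring is at most $2^{\omega(k)+1}$-to-one on these classes. Therefore
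$$
\varphi(k)\ \leq\ 72\cdot2^{\omega(k)}\tau(k^2),
$$
and $k$ is bounded by an absolute constant.

If $q$ divided $\gamma$, it would divide the trace $2(r-s)$, and hence both $r$ and $s$. Then $q^2$ would divide $r$, $s$ and $kq$, which is false. So $(\gamma)=\mathfrak{k}\,\mathfrak{q}^2$, where the ideals $\mathfrak k$ and $\mathfrak q$ have norms $k^2$ and $q$.

Since $f$ represents $q$, its ideal class is $[\mathfrak q]^{\pm1}$. The square of this class contains an ideal of bounded norm, so there are $O(1)$ possibilities for that square. By genus theory, each class has at most $2^{\omega(D)-1}$ square roots. This proves the theorem.

\section{Statements and Proofs of Some Auxiliary Lemmas.}\label{technical}

The first six lemmas of this section are known. For Lemma \ref{forms} see \cite{Cox}; the count of primes is a case of the Chebotarev density theorem. For Lemmas \ref{large} and \ref{linnik} see Chapter 7 and Corollary 18.8 of \cite{IK}, and for Lemma \ref{brun} see \cite[Theorem 2.2]{HR}.

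\begin{lemma}\label{forms}
If $p$ is inert, then $V_f$ meets every reduced class modulo $p^2$. For large $x$, the number of primes $q\leq x$ in $V_f$ is $\gg_f x/\log x$.
\end{lemma}

\begin{lemma}{\bf (The Large Sieve)}\label{large}
\begin{enumerate}
\item[(a)] If the points $\theta_r\in\R/\Z$ are at mutual distance at least $\delta$, then the matrix $(e^{2\pi in\theta_r})_{n\leq N,\,r}$ has squared operator norm at most $N+\delta^{-1}$.
\item[(b)] If a non-empty set of integers $W\subseteq[1,N]$ misses $\nu(p)$ classes modulo $p$, then $\sum_{p\leq Q}\nu(p)/p\leq(N+Q^2)/|W|$.
\item[(c)] With $\chi$ running over the primitive characters of conductor at most $Q$,
$$
\sum_\chi\Bigl|\sum_{n\leq N}c_n\chi(n)\Bigr|^2\ \leq\ (N+Q^2)\sum_{n\leq N}|c_n|^2 .
$$
\end{enumerate}
\end{lemma}

\begin{lemma}{\bf (Brun's Sieve)}\label{brun}
The number of positive integers $n\leq N$ which avoid $\nu(p)\leq2$ given classes modulo each odd prime $p\leq N^{1/5}$ is $\ll N\prod_p(1-\nu(p)/p)$.
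\end{lemma}

\begin{lemma}{\bf (Linnik's Theorem)}\label{linnik}
There is an absolute constant $L$ such that, for $Q\geq2$ and $y\geq Q^L$, every reduced class modulo $Q$ contains $\gg y/(Q^{3/2}\log y)$ primes up to $y$.
\end{lemma}

The next result follows from \cite[Lemma 1]{HB}, applied to the class $-1$ modulo $16|D|$.

\begin{lemma}{\bf (Heath-Brown)}\label{hb}
There is an $\eta>1/4$, depending on $D$, such that for large $P$ there are $\gg_D P/\log^2P$ primes $p\in[P/\log^3P,\,P]$ with $p\equiv-1\pmod{16|D|}$ for which $(p-1)/2$ has no prime factor below $P^\eta$.
\end{lemma}

Furstenberg \cite[Theorem IV.1]{Furstenberg} proved that every irrational point of $\R/\Z$ has a dense orbit under the semigroup generated by two multiplicatively independent positive integers. We use the following consequence.

\begin{lemma}{\bf (Furstenberg)}\label{furstenberg}
If a non-empty closed subset of $\R/\Z$ is mapped into itself by two multiplicatively independent positive integers, then it contains a rational point.
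\end{lemma}

It remains to prove the two lemmas stated in earlier sections.
\bigskip

\noindent{\bf Proof of Lemma \ref{translates}.} For a set $A+b$, choose $b'\in B\setminus\{b\}$ and put $h=b'-b$. Every large $n\in A+b$ has $n+h\in V_f$. The sets $a+B$ are treated in the same way. We obtain nonzero integers $h_1,\dots,h_s$ such that every large $n$ in the union has $n+h_i\in V_f$ for some $i$.

Choose distinct inert primes $p_i\nmid mh_i$. By Lemma \ref{forms} and the Chinese Remainder Theorem, there are arbitrarily large $n\in m^2V_f$ with $n+h_i\equiv p_i\pmod{p_i^2}$ for every $i$. These $n$ lie outside the union. \qed
\bigskip

\noindent{\bf Proof of Lemma \ref{rigid}.} Suppose that $-Ddu\notin\square$. Then $u\neq0$, and the inert primes with $(-du/p)=1$ include all primes in some reduced residue class. For each large prime $p$ of this kind, the condition $p\,\|\,u+dw^2$ defines $2(p-1)$ classes modulo $p^2$, all of which $W$ avoids. The sum of $1/p$ over these primes diverges. So $W$ has density zero, contrary to our assumption. \qed

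\section{Proof of Proposition \ref{centre}.}

We may translate so that $A,B\subseteq\Z$. For each $j$, some class modulo $\ell^{2j}$ contains infinitely many elements of both $A$ and $-B$. Otherwise the multiples of $\ell^{2j}$ in $A+B$ would lie in finitely many sets $a+B$ and $A+b$, contrary to Lemma \ref{translates}. By compactness, there is a $z\in\Z_\ell$ all of whose neighbourhoods contain infinitely many elements of both $A$ and $-B$.

Let $a\in A$, and choose distinct $b_i\in B$ tending $\ell$-adically to $-z$. For large $i$ we have $a+b_i\in V_f$, so $a-z\in C_\ell$. Similarly $B+z\subseteq C_\ell$. If $z'$ lies in the closures of both $A$ and $-B$, then $z'-z\in C_\ell\cap(-C_\ell)=\{0\}$.

Finally, put $\alpha=a-z$ and $\beta=b+z$, and suppose that (\ref{no_cancel}) fails. Then $\alpha$ and $\beta$ are nonzero, they have the same valuation, and
$$
-\beta/\alpha\ =\ 1-(\alpha+\beta)/\alpha\ \in\ 1+4\ell\,\Z_\ell .
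$$
Every element of $1+4\ell\,\Z_\ell$ is a square. Hence $-\beta\in C_\ell$, which is impossible.

\section{Proof of Proposition \ref{two_adic}.}

Here $C_2$ consists of $0$ and the numbers $2^jw$ with $j\in\Z$ and $w\in1+4\Z_2$. Define the {\it level} of $a\in A$ to be $v_2(a-z)$, and that of $b\in B$ to be $v_2(b+z)$. A finite level is {\it full} if both $A$ and $B$ occupy it, and {\it empty} if neither does.

By Proposition \ref{centre}, each set occupies arbitrarily large finite levels. A sum involving an element of large finite level lies in $S$, because there are only finitely many exceptional pairs. For large $j$ we therefore have two rules.
\begin{enumerate}
\item[(1)] Levels $j$ and $j+1$ cannot be occupied one by $A$ and the other by $B$. Otherwise some sum would have odd part $\equiv3\pmod4$.
\item[(2)] Either level $j$ is full, or level $j+1$ is not empty. To see this, write $2^{j+1}=a+b$. If the levels of $a$ and $b$ differ, then $v_2(a+b)$ is the smaller of them. If they agree, then $v_2(a+b)$ exceeds their common value by exactly $1$.
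\end{enumerate}

Suppose that a large level $j$ is occupied by $A$ alone. By (1) and (2), so is level $j+1$, and hence so is every higher level. This is impossible, and the same holds with $B$ in place of $A$. So every large level is full or empty, and by (1) and (2) the two kinds alternate.

Choose $\sigma\in\{0,1\}$ so that the large full levels are the numbers $\sigma+2i$, and put $q_i=2^\sigma4^i$. For large $i$ write
$$
2q_i=a_i+b_i,\qquad a_i=q_i+t_i\in A,\qquad b_i=q_i-t_i\in B .
$$
Level $\sigma+2i+1$ is empty, so $a_i$ and $b_i$ both have level $\sigma+2i$. Define $\epsilon_i$ by $t_{i+1}-t_i=4\epsilon_iq_i$. Then
$$
a_{i+1}+b_i=q_i(5+4\epsilon_i),\qquad a_i+b_{i+1}=q_i(5-4\epsilon_i).
$$
Both numbers lie in $S$ and have valuation $v_2(q_i)$. Hence $5\pm4\epsilon_i$ are positive integers $\equiv1\pmod4$, and so $\epsilon_i\in\{-1,0,1\}$.

In the same way, the sums $a_{i+2}+b_i$ and $a_i+b_{i+2}$ show that both of the numbers
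$$
17\pm(4\epsilon_i+16\epsilon_{i+1})
$$
lie in $S$. If $(\epsilon_i,\epsilon_{i+1})$ were $\pm(1,0)$, $\pm(0,1)$ or $\pm(1,1)$, one of these numbers would be $21$, $33$ or $-3$, respectively. None of them is in $S$. Therefore $\epsilon_{i+1}=-\epsilon_i$ for all large $i$.

It follows that $t_i+\frac45\epsilon_iq_i$ is eventually constant. Since $a_i\to z$ and $q_i\to0$ in $\Q_2$, the constant is $z$. Thus $z$ is rational, and
$$
a_i-z=q_i\Bigl(1-{4\epsilon_i\over5}\Bigr),\qquad b_i+z=q_i\Bigl(1+{4\epsilon_i\over5}\Bigr).
$$
If the $\epsilon_i$ vanish, we take $c=2^\sigma$. Otherwise they alternate between $1$ and $-1$, and we take $c=2^\sigma/5$. In both cases (a) and (b) hold.

\section{Proof of Proposition \ref{sieve_prop}.}

In this section and the next, $U_1$ and $U_2$ are as in the proposition. Implied constants, and the meaning of ``large'', depend only on $f$, $K$ and the $\ell_i$.

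Call a set $U$ of integers {\it half-full at} $P$ if there is a set $\cG$ of at least $P/\log^3P$ inert primes in $[P/\log^3P,\,P]$ with the following property. For each $p\in\cG$ there is a sign $\epsilon_p$ such that $U$ meets all but at most $P^{4/5}$ of the classes $r$ modulo $p$ with $(r/p)=\epsilon_p$.

The next three lemmas are proved in Section \ref{last}.

\begin{lemma}\label{start}
If $P$ is a large integer and (iii) holds with $M=P!$, then $U_1$ and $U_2$ are half-full at $P$.
\end{lemma}

\begin{lemma}\label{classes}
Let $P$ be large and put $x=P^{18/5}$. If $U_2$ is half-full at $P$, then all but $O(x^{9/20})$ elements of $U_1\cap[1,x]$ have the form $dw^2$, where $d$ lies in a set of $O(\log^{24}x)$ squarefree numbers. The same holds with $U_1$ and $U_2$ interchanged.
\end{lemma}

\begin{lemma}\label{propagate}
If $P$ is large and $U_1,U_2$ are half-full at $P$, then they are half-full at every $P'\in[P,2P]$.
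\end{lemma}

Take $M=P!$ for one large integer $P$. By Lemmas \ref{start} and \ref{propagate}, the conclusion of Lemma \ref{classes} then holds for both sets and all large $x$. In particular $U_j(x)\ll\sqrt x\log^{24}x$.

Let $0<\delta<1/20$ be a sufficiently small absolute constant. Call a positive squarefree $d$ {\it popular} for $U_j$ if the set
$$
W_j(d)=\{w\geq1\ :\ dw^2\in U_j\cap[1,x]\}
$$
has at least $x^{1/2-\delta}$ elements. This forces $d\leq x^{2\delta}$.

Only $O(x^{1/2-\delta}\log^{24}x)$ elements of $U_j\cap[-K,x]$ do not come from a popular $d$. They take part in $O(x^{1-\delta}\log^{48}x)$ sums up to $x-K$. So, by (ii) and Lemma \ref{forms}, there are $\gg x/\log x$ primes $q>\sqrt{x}$ such that
\begin{equation}\label{covered}
kq=d_1w_1^2+d_2w_2^2,\qquad w_j\in W_j(d_j),\qquad d_j\ {\rm popular\ for}\ U_j .
\end{equation}

We claim that $-Dd_1d_2\in\square$ whenever $d_1$ is popular for $U_1$ and $d_2$ is popular for $U_2$. Suppose not. Then there is a reduced class modulo $4|D|d_1d_2$ whose primes are inert and satisfy $(-d_1d_2/p)=1$. By Lemma \ref{linnik} and our choice of $\delta$, this class contains at least $x^{1/10}$ primes $p\leq x^{1/8}$.

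If $W=W_j(d_j)$ occupies at most $3p^2/4$ classes modulo $p^2$, then Parseval's identity and Cauchy's inequality give
$$
\sum_{0<h<p^2}\Bigl|\sum_{w\in W}e^{2\pi ihw/p^2}\Bigr|^2\ \geq\ {|W|^2\over3}.
$$
The fractions $h/p^2$ with $p\leq x^{1/8}$ are distinct and at least $x^{-1/2}$ apart. By Lemma \ref{large}(a), this inequality holds for only $O(\sqrt x/|W|)=O(x^\delta)$ of these primes. So our class contains a prime $p>K$ for which both sets $W_j(d_j)$ occupy more than $3p^2/4$ classes modulo $p^2$.

Choose an integer $\lambda$ with $p\,\|\,d_1\lambda^2+d_2$. The sets $W_1(d_1)$ and $\lambda W_2(d_2)$ share more than $p^2/2$ classes modulo $p^2$, so they share a reduced class. For $w_1\equiv\lambda w_2$ in that class we have
$$
d_1w_1^2+d_2w_2^2\ \equiv\ w_2^2(d_1\lambda^2+d_2)\pmod{p^2}.
$$
This contradicts (i), and the claim follows.

Consequently, for each large $x$, each $U_j$ has exactly one popular value $d_j$. By (\ref{covered}), the greatest common divisor of $d_1$ and $d_2$ divides $k$. By the claim, a prime dividing just one of them divides $D$. Hence $d_j\mid kD$.

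Now fix $w_2$. For every prime $p\leq x^{1/10}$ with $(D/p)=1$ and $p\nmid2kDw_2$, equation (\ref{covered}) excludes two classes of $w_1$ modulo $p$. By Lemma \ref{brun}, the number of possible $w_1$ is
$$
\ll\ \Bigl({w_2\over\varphi(w_2)}\Bigr)^2{\sqrt x\over\log x}.
$$
We sum over $w_2$, and use Cauchy's inequality with the standard bound $\sum_{w\leq y}(w/\varphi(w))^4\ll y$. This gives
$$
{x\over\log x}\ \ll\ {\sqrt x\over\log x}\ |W_2(d_2)|^{1/2}\,x^{1/4}.
$$
So $|W_2(d_2)|\gg\sqrt x$, and likewise $|W_1(d_1)|\gg\sqrt x$. In particular $U_j(x)\gg\sqrt x$.

Some pair $(d_1,d_2)$ occurs for arbitrarily large $x$. For this pair, the set $\{w\geq1 : d_2w^2\in U_2\}$ has positive upper density. Lemma \ref{rigid} shows that $-Dd_2u\in\square$ for every $u\in U_1$, which means that $U_1\subseteq d_1\square$. By symmetry $U_2\subseteq d_2\square$, and the proposition is proved.

\section{Proof of Lemmas \ref{start}, \ref{classes} and \ref{propagate}.}\label{last}

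\noindent{\bf Proof of Lemma \ref{start}.} Consider the primes $p$ of Lemma \ref{hb}. They are inert, since $(D/\cdot)$ is an odd character modulo $|D|$. Let $R_p$ be the group of nonzero squares modulo $p$. As $p-1$ divides $M$, the map $e\mapsto g(e)$ induces a homomorphism
$$
\phi_p\ :\ (\Z/M\Z)^3\ \longrightarrow\ R_p .
$$

We first discard the primes for which $\phi_p$ is not onto, using the counting argument of \cite{GM}. For such a prime, the image has at most $T=P^{1-\eta}$ elements. By the pigeonhole principle, $p$ divides the numerator of $\prod\ell_i^{2e_i}-1$ for some nonzero $e\in\Z^3$ with $|e_i|\leq T^{1/3}$. There are $O(T)$ such numerators, and each has $O(T^{1/3})$ prime factors. So we discard $O(T^{4/3})$ primes, which is $o(P/\log^2P)$ because $\eta>1/4$.

Fix $j$, and let $\mu$ be the uniform probability measure on the classes in (iii). By Parseval's identity,
$$
\sum_\psi|\hat\mu(\psi)|^2\ \leq\ K,
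$$
where $\psi$ runs over the characters of $(\Z/M\Z)^3$. Suppose that the image of these classes under $\phi_p$ misses a proportion $\beta_p$ of $R_p$. Parseval's identity on $R_p$ and Cauchy's inequality give
$$
\sum_{\chi\neq1}|\hat\mu(\chi\circ\phi_p)|^2\ \geq\ {1\over1-\beta_p}-1\ \geq\ \beta_p ,
$$
where $\chi$ runs over the characters of $R_p$.

For a given $p$, the characters $\chi\circ\phi_p$ with $\chi\neq1$ are distinct, and each has an order $n\geq P^{1/4}$ which divides $p-1$. So a given $\psi$ arises from at most $P^{3/4}$ primes. It follows that $\sum_p\beta_p\leq KP^{3/4}$, and so $\beta_p\leq P^{-1/5}$ for all but $KP^{19/20}$ primes. The remaining primes show that $U_j$ is half-full at $P$, with $\epsilon_p=(\alpha_j/p)$. \qed
\bigskip

\noindent{\bf Proof of Lemma \ref{classes}.} Let $\cG$ and $\epsilon_p$ be as in the definition for $U_2$, and put $G=|\cG|$. Consider the classes $r$ modulo $p$ with $(-r/p)=\epsilon_p$. Let $E_p$ be the set of those for which $U_2$ misses $-r$, so that $|E_p|\leq P^{4/5}$.

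For each of the other classes $r$, choose $u'\in U_2$ with $u'\equiv-r\pmod p$. By (i), every element of $U_1$ in the class $r$ is $\equiv-u'\pmod{p^2}$. Let $Z_p$ be the set of these classes $-u'$ modulo $p^2$, so that $|Z_p|\leq P$. Classes with a single lift are also the subject of the sieve in \cite{ES}; here we need a power saving for them.

Every $u\in U_1\cap[1,x]$ is of at least one of the following three types.
\bigskip

\noindent{\it Type 1: $u$ lies in $E_p$ for at least $G/10$ primes $p\in\cG$.}

The function $F_p=1_{E_p}-|E_p|/p$ has period $p$ and mean zero. Its mean square is at most $\kappa=P^{-1/5}\log^3P$. Put
$$
\Phi(n)=\sum_{p<p'}F_p(n)F_{p'}(n),
$$
with $p,p'\in\cG$. This is a trigonometric polynomial whose frequencies are reduced fractions with denominators $pp'\leq P^2$. The squared moduli of its coefficients sum to at most $G^2\kappa^2$. By Lemma \ref{large}(a),
$$
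\sum_{n\leq x}\Phi(n)^2\ \ll\ P^4G^2\kappa^2 .
$$
For $u$ of Type 1 we have $\sum_pF_p(u)\geq G/20$. As $|F_p|\leq1$, this gives $\Phi(u)\gg G^2$. So the number of such $u$ is $\ll P^4\kappa^2/G^2\ll P^{8/5}\log^{12}P$.
\bigskip

\noindent{\it Type 2: $u$ lies in $Z_p$ for at least $G/10$ primes $p\in\cG$.}

Let $E$ be the set of these $u$, and put $N=|E|$. We may assume that $N\geq200P$. Let $T$ count the triples $(u,u',p)\in E\times E\times\cG$ with $u\neq u'$ and $p^2\mid u-u'$. By Cauchy's inequality,
$$
T\ \geq\ {(NG/10)^2\over GP}-NG\ \geq\ {N^2G\over200P}\ \gg\ {N^2\over\log^3P}.
$$
Also $T\leq N^2$, since $p^2p'^2>x$ for $p,p'\in\cG$.

In each triple we have $u=u'+hp^2$, where $0<|h|\leq H=P^{8/5}\log^6P$. By Cauchy's inequality again, there are at least $T^2/(2HN)$ quadruples $(u',h,p_1,p_2)$ for which $u_1=u'+hp_1^2$ and $u_2=u'+hp_2^2$ both lie in $E$. Exactly $T$ of these have $p_1=p_2$. For the rest,
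$$
u_1-u_2=h(p_1-p_2)(p_1+p_2)\neq0 .
$$
By the divisor bound, each pair $(u_1,u_2)$ then comes from at most $P^{o(1)}$ quadruples. Thus $T^2/(HN)\leq N^2P^{o(1)}$, and so $N\leq P^{8/5+o(1)}$.

Since $x^{9/20}=P^{81/50}$, Types 1 and 2 together account for $O(x^{9/20})$ elements.
\bigskip

\noindent{\it Type 3: $(-u/p)=\epsilon_p$ for fewer than $G/5$ primes $p\in\cG$.}

We treat these by a standard variant of Linnik's argument for the least non-residue. Write $u=dw^2$ with $d$ squarefree. At most three primes of $\cG$ divide $u$, so
$$
\Bigl|\sum_{p\in\cG}\epsilon_p\Bigl({-1\over p}\Bigr)\Bigl({d\over p}\Bigr)\Bigr|\ \geq\ {G\over2}.
$$
On odd primes, $(d/\cdot)$ agrees with a primitive character of conductor at most $4x$, and distinct $d$ give distinct characters. The eighth power of our sum is a character sum of length $P^8$, whose coefficients have squares summing to at most $8!\,G^8$. By Lemma \ref{large}(c), the number of possible $d$ is
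$$
\ll\ {(P^8+x^2)\,G^8\over G^{16}}\ \ll\ \log^{24}P .
$$
This proves the lemma. \qed
\bigskip

\noindent{\bf Proof of Lemma \ref{propagate}.} Put $x=P^{18/5}$. Lemma \ref{classes} gives $U_j(x)\ll\sqrt x\log^{24}x$ for $j=1,2$. By (ii) and Lemma \ref{forms},
$$
(U_1(x)+K+1)(U_2(x)+K+1)\ \gg\ {x\over\log x}.
$$
Hence $U_j(x)\gg\sqrt x/\log^{25}x$.

Fix $j$. By Lemma \ref{classes} again, there are a positive integer $d\leq x$ and a set $W\subseteq[1,\sqrt x]$ with $|W|\gg\sqrt x/\log^{49}x$, such that $dw^2\in U_j$ for all $w\in W$. If $W$ misses $\nu(p)$ classes modulo $p$, then Lemma \ref{large}(b) gives
$$
\sum_{p\leq2P}{\nu(p)\over p}\ \ll\ P^{1/5}\log^{49}P .
$$
So $\nu(p)\leq P^{4/5}$ and $p\nmid d$ for all but $O(P^{2/5}\log^{49}P)$ primes $p\leq2P$. For each such prime, $U_j$ meets all but at most $P^{4/5}$ of the classes $r$ with $(r/p)=(d/p)$. The interval $(P'/2,P']$ contains $\gg P/\log P$ inert primes, so $U_j$ is half-full at $P'$. \qed

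\end{document}
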